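# The Carathéodory metric on the universal Teichmüller space, and the converse of Kra's theorem in genus at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Carathéodory and Teichmüller metrics differ on every infinite-dimensional Teichmüller space, including the universal one. Hence they agree only in dimension at most one, and the universal Teichmüller space is not biholomorphic to a convex domain. We also prove the Gekhtman–Markovic conjecture for $T_{g,n}$ whenever $g\ge5$.

## 1. Introduction

Let $X$ be a hyperbolic Riemann surface, $T(X)$ its Teichmüller space relative to the ideal boundary, and $Q(X)$ the space of integrable holomorphic quadratic differentials. Let $\Delta$ be the unit disc, so that $T(\Delta)$ is the universal Teichmüller space.

By Royden and Gardiner, the Teichmüller distance $d_T$ is the Kobayashi distance. Krushkal [K1] identified the pluricomplex Green function as $\log\tanh d_T$. The Carathéodory distance $d_C\le d_T$ is defined by
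$$\tanh d_C(x,y)=\sup\{|F(x)| : F\colon T(X)\to\Delta\text{ holomorphic},\ F(y)=0\}.$$
Thus $d_C=d_T$ says that the Green function is generated by bounded holomorphic functions.

Let $\Phi$ be the projection from Beltrami coefficients to $T(X)$. For $0\neq q\in Q(X)$ put $\mu_q=\bar q/|q|$. The *Teichmüller disc* of $q$ is $t\mapsto\Phi(t\mu_q)$, $t\in\Delta$. A *retraction for $q$* is a holomorphic $F\colon T(X)\to\Delta$ with $F(\Phi(t\mu_q))=t$. One exists exactly when $d_C=d_T$ on the disc.

### Previous results

Markovic [M] proved $d_C\ne d_T$ for closed surfaces. Gekhtman and Markovic [GM] extended this to all finite dimensions $\ge2$. Lin and Markovic [LM] proved it for all infinite-dimensional spaces but seven, and left those open. The seven include the spaces of the disc, the punctured disc and the annulus.

For $X$ of finite type $(g,n)$, Kra [Kra] showed that $q$ has a retraction if all its zeros in $X$ have even order. Gekhtman and Markovic conjectured the converse and proved it for $T_{0,5}\cong T_{1,2}$. Lin and Su [LS] proved it for $T_{0,6}\cong T_{2,0}$. Apisa, Aygun, Novikov and Zimmer [AANZ] proved it in genus zero, and in genus one except for the ornithorynque. In higher genus they proved it for almost every differential in each stratum, with five exceptional families of strata.

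### New results

**Theorem A.** *$d_C=d_T$ on $T(X)$ if and only if $\dim T(X)\le1$. In particular, $d_C\neq d_T$ on the universal Teichmüller space.*

Our proof treats all dimensions from $4$ to $\infty$ at once. Dimensions $2$ and $3$ are covered by [M, GM]. The theorem contradicts the assertion in [K2, K3] that the two metrics agree on $T(\Delta)$.

On convex domains in complex Banach spaces, the Carathéodory and Kobayashi distances agree [DTV]. This answers a question of Sullivan recorded in [K4].

**Corollary.** *The universal Teichmüller space is not biholomorphic to a convex domain in any complex Banach space.*

The counterexamples can be made explicit.

**Theorem B.** *Let $q=z(z-c)^2dz^2$ on $\Delta$, with $0<|c|<3/5$. Then $d_C<d_T$ for every pair of distinct points on the Teichmüller disc of $q$.*

**Theorem C.** *Let $X$ have finite type $(g,n)$ with $g\ge5$. Then $q\in Q(X)\setminus\{0\}$ has a retraction if and only if all its zeros in $X$ have even order.*

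We do not settle the remaining cases of the conjecture in genus $1$ to $4$.

On $\Delta$, an odd zero alone is not an obstruction. Write the normalized solution of the Beltrami equation as $z+b_1/z+b_2/z^2+\cdots$ outside $\Delta$. Schiffer's classical inequality gives $|b_2|\le 2/3$, and the derivative of $b_2$ at the origin is $\nu\mapsto\pi^{-1}\int\nu z\,dA$. By the Schwarz lemma, $\frac32b_2$ is a retraction for $z\,dz^2$.

We show instead that a retraction stays constant when an even zero is moved (§3). Moving a double zero into a simple zero traces out a cusp, and no holomorphic function has the required values and derivatives along that cusp (§4). This proves Theorems A and B (§5). For Theorem C, we show that the locus of differentials with retractions has no positive transverse Lyapunov exponent (§6), which bounds the genus (§7).

## 2. Retractions

We use the following standard facts [GL].

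- $\Phi$ is a holomorphic submersion. The pairing $\int\nu\varphi$ identifies the tangent space at the base point with $Q(X)^*$.
- Changes of base point are biholomorphic, and Teichmüller discs are isometric.
- **(F)** Pulling back a Beltrami coefficient by a quasiconformal homeomorphism supported in a closed disc, or a closed once-punctured disc, does not change its class. This is Alexander's trick.

**Lemma 2.1.** *If $d_C=d_T$ for two distinct points of the disc of $q$, or the infinitesimal metrics agree on a nonzero vector tangent to it, then $q$ has a retraction.*

*Proof.* Take the pointwise limit of a normalized maximizing sequence along an ultrafilter. By Montel's theorem it is holomorphic on finite-dimensional slices. Being bounded, it is holomorphic. By the Schwarz lemma it restricts to an automorphism on the disc. Compose with the inverse of that automorphism. ∎

Given a retraction $F$ for $q$, define $\widetilde F(h)=F(\Phi(h\mu_q))$ on the unit ball of $L^\infty(X)$, and let $L=d\widetilde F_0$. This is an infinite-dimensional version of Markovic's restriction to a polydisc [M].

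**Lemma 2.2.**

1. *$L$ is a positive functional. There is $\theta\ge0$ such that $d(F\circ\Phi)_0(\nu)=\theta\int\nu q$ for all compactly supported $\nu$.*
2. *If $\|h\|_\infty\le\frac14$, then $|\widetilde F(h)-L(h)|\le16L(|h|^2)$.*
3. *For $|\zeta|=1$ put $\mathcal P_\zeta(z)=(1-|z|^2)/|\zeta-z|^2$. Then $\mathcal P_\zeta(\widetilde F(h))\ge\operatorname{ess\,inf}\mathcal P_\zeta(h)$.*

*Proof.* (1) We have $\|L\|\le1=L(1)$, so $L$ is positive. The derivative of $F$ lies in $Q(X)^{**}$. By Goldstine's theorem it is the weak-star limit of a bounded net in $Q(X)$. A subnet converges locally uniformly to some $\varphi\in Q(X)$, which represents the derivative on compactly supported $\nu$. Positivity gives $\varphi/q\ge0$, so this meromorphic function is constant.

(2) Write $\widetilde F=\sum_{n\ge1}F_n$ as a sum of homogeneous polynomials. For $\|u\|_\infty\le1$, the function $1-\widetilde F(tu)/t$ has nonnegative real part on $\Delta$. Carathéodory's coefficient inequality gives
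$$|F_n(u)|\le2(1-\operatorname{Re}L(u)),\qquad n\ge2.$$
For $\|h\|_\infty\le\frac12$ and $|\sigma|=1$, take $u=1-4|h|^2+\sigma h-\bar\sigma\bar h$. Then $|u|^2\le(1-4|h|^2)^2+4|h|^2\le1$, so $|F_n(u)|\le8L(|h|^2)$.

The coefficient of $\sigma^n$ in the trigonometric polynomial $F_n(u)$ is $F_n(h)$. Hence $|F_n(h)|\le8L(|h|^2)$. Apply this to $2h$ and sum over $n\ge2$.

(3) Since $\widetilde F(t)=t$ for constants $t\in\Delta$, the Schwarz lemma gives
$$\left|\frac{\widetilde F(h)-t}{1-\bar t\widetilde F(h)}\right|\le\left\|\frac{h-t}{1-\bar th}\right\|_\infty .$$
Subtract the squares from $1$, divide by $1-|t|^2$, and let $t\to\zeta$. ∎

## 3. Moving an even zero

Suppose $q$ has even order $2j-2\ge0$ at a point of $X$ or at a puncture. On a small disc $D$ around that point, write $q=(d\pi)^2$. Here $\pi\colon D\to B=\{|\xi|<r\}$ has degree $j$ and is branched only at the centre, which it sends to $0$.

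Fix a real $\psi\in C_c^\infty(B)$ equal to $1$ near $0$. For small $\sigma\in\mathbb C$ put $\Psi_\sigma(\xi)=\xi+\sigma\psi(\xi)$. Let $\mu_\sigma$ be the Beltrami coefficient of $\Psi_\sigma\circ\pi$, extended by zero, and let $X_\sigma$ be the resulting surface. It carries a differential $q_\sigma\in Q(X_\sigma)$, equal to $(d(\Psi_\sigma\circ\pi))^2$ on $D$ and to $q$ elsewhere. This is the usual *rel deformation*.

**Proposition 3.1.** *If $F$ is a retraction for $q$, then for all small $\sigma$ it is also a retraction for $q_\sigma$. In particular, $F(\Phi(\mu_\sigma))=0$.*

*Proof.* For small $(t,\tau)$, consider the Beltrami coefficient that equals $t\mu_q$ off $D$ and is that of $\pi+t\bar\pi+\tau\,\psi\circ\pi$ on $D$. Let $H(t,\tau)$ be the value of $F$ at its class. Then $H$ is holomorphic and $H(t,0)=t$.

Let $\Psi$ be any diffeomorphism of $B$ that is the identity near $\partial B$, with $\Psi(0)=\tau$ small. Put $h_\Psi=\Psi_{\bar\xi}/\Psi_\xi$. The map $\Psi_\tau^{-1}\circ\Psi$ fixes $0$, so it lifts through $\pi$ to a quasiconformal map that is the identity near $\partial D$. By (F),
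$$H(0,\tau)=\widetilde F(h_\Psi\circ\pi),\tag{3.1}$$
where $h_\Psi\circ\pi$ is extended by zero. We use (3.1) with two choices of $\Psi$.

*First choice.* Take $\Psi=\xi+\tau\psi_1$, where $\psi_1$ is any cutoff like $\psi$. Then $h_\Psi=\tau\bar\partial\psi_1/(1+\tau\partial\psi_1)$ and $\int\bar\partial\psi_1=0$. Lemma 2.2(1) and (2) give
$$\limsup_{\tau\to0}|H(0,\tau)|/|\tau|^2\le C\int|\nabla\psi_1|^2,$$
with $C$ independent of $\psi_1$. A point has zero capacity, so the right side can be made arbitrarily small. Thus $H(0,\tau)/\tau^2$ is holomorphic and vanishes at $0$.

*Second choice.* Write $\xi=x+iy$ and choose smooth functions as follows:

- $\alpha$ is supported in $(-r/2,r/2)$, with $\alpha(0)=1$;
- $\beta$ is supported in $(-1,1)$, with $0\le\beta\le1=\beta(0)$;
- $\chi\ge0$ is compactly supported in $B$ and equals $1$ on $|\xi|\le3r/4$;
- $\eta$ is bounded and nondecreasing, with $\eta(y)=y$ on $[-1,1]$.

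For small real $\tau$ with $|\tau\alpha'|\le\frac12$, and small $\varepsilon>0$, let $\Psi=u+iv$, where
$$u=x+\tau\alpha(x)\beta(y/\varepsilon),\qquad v=y+\varepsilon\chi(\xi)\eta(y/\varepsilon).$$
We have
$$\mathcal P_{-1}(h_\Psi)=\frac{u_xv_y-u_yv_x}{u_x^2+v_x^2}.$$
On the rectangle $|x|\le r/2$, $|y|\le\varepsilon$, we have $v=2y$, so this equals $2/u_x\ge4/3$. Elsewhere $u=x$, so it equals $v_y/(1+v_x^2)\ge1-O(\varepsilon)$. In particular $\Psi$ is a diffeomorphism, and $\Psi(0)=\tau$.

Apply (3.1) and Lemma 2.2(3), and let $\varepsilon\to0$. We get $\mathcal P_{-1}(H(0,\tau))\ge1$, hence $\operatorname{Re}H(0,\tau)\le0$.

Conjugating $\Psi$ by the rotation $e^{i\phi}$ multiplies $\tau$ by $e^{i\phi}$ and the values of $h_\Psi$ by $e^{2i\phi}$. Using $\zeta=-e^{2i\phi}$, we obtain
$$\operatorname{Re}\big(H(0,\tau)/\tau^2\big)\le0$$
for all small complex $\tau$. This function vanishes at $0$, so the maximum principle gives $H(0,\tau)\equiv0$.

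*Conclusion.* The restriction of $F$ to the disc of $q_\sigma$ is a self-map of $\Delta$, equal to $H(t,\sigma+t\bar\sigma)$ for small $t$. It fixes $0$ and has derivative $\partial_tH(0,\sigma)$ there. This derivative is holomorphic in $\sigma$, has modulus at most $1$, and equals $1$ at $\sigma=0$. It is therefore identically $1$, and the self-map is the identity. ∎

## 4. Colliding a double zero with a simple zero

**Theorem 4.1.** *Suppose $q\in Q(X)$ satisfies the following conditions.*

(a) *In some chart whose image contains $I=[-2,3]$, we have $q=(z-1)^2(z+2)\,dz^2$.*

(b) *Some compactly supported $\nu$ satisfies $\int\nu\varphi=\int\mu_q\varphi$ for all $\varphi\in Q(X)$.*

*Then $q$ has no retraction.*

*Proof.* Suppose $F$ is a retraction. By (b), $1=L(1)=\theta\int\nu q$, so $\theta\ne0$. Shrink the chart to an open ellipse $U$ with foci $-2$ and $3$. Let $K\subset U$ be a smaller closed confocal ellipse.

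**Step 1: a two-parameter family.** For $p=(a,b)\in\mathbb C^2$ let $P_p(w)=w^3+aw+b$. Let
$$S_p(w)=\tfrac25w^{5/2}(1+O(w^{-2}))$$
be the termwise primitive of $\sqrt{P_p}$ at infinity. It contains only half-integer powers. Put $Z_p=(\frac52S_p)^{2/5}=w+O(1/w)$.

Along the cusp $p(s)=(-3s^2,2s^3)$ we have
$$P_{p(s)}=(w-s)^2(w+2s),\qquad Z_{p(s)}=(w+2s)^{3/5}(w-3s)^{2/5}.$$
Define $f_p=Z_p^{-1}\circ Z_{p(1)}$. It is the unique germ $z+O(1/z)$ at infinity that pulls $P_p\,dw^2$ back to $P_{p(1)}\,dz^2$.

We claim that, for $p$ in a neighbourhood $\mathcal N$ of $p([0,1])$, the germ $f_p$ extends univalently to $\mathbb C\setminus K$ and depends holomorphically on $p$. By the Schwarz–Christoffel formula and reflection, for $0\le s\le1$ the map $Z_{p(s)}$ sends $\mathbb C\setminus sI$ conformally onto $\mathbb C\setminus sV$, where
$$V=[0,108^{1/5}e^{2\pi i/5}]\cup[0,108^{1/5}e^{-2\pi i/5}].$$
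Since $sV\subset V$, the map $f_{p(s)}$ is univalent on $\mathbb C\setminus I$.

Now take a thin ellipse around $sI$. For $p$ near $p(s)$ it contains the roots of $P_p$. Outside it, $S_p^2/w^5$ is single-valued and zero-free, and depends holomorphically on $p$. So $Z_p$ is defined there and is close to $Z_{p(s)}$. If the ellipse is thin enough and $p$ is close enough to $p(s)$, then $Z_p^{-1}$ is defined on $Z_{p(1)}(\mathbb C\setminus K)$. This proves the claim.

For $p\in\mathcal N$, choose a quasiconformal homeomorphism $g$ of $\mathbb C$ that equals $f_p$ off a compact subset of $U$. Transfer its Beltrami coefficient to $X$, and call the resulting class $\Xi(p)\in T(X)$. By (F), this class does not depend on $g$.

To see that $\Xi$ is holomorphic, fix such a $g$ for $p_0$. Let $K'\subset U$ be a closed ellipse containing $K$, off which $g=f_{p_0}$. Let $\chi$ be smooth, zero near $g(K')$, and equal to $1$ off a compact subset of $g(U)$. For $p$ near $p_0$,
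$$G_p(w)=w+\chi(w)\big(f_p(g^{-1}(w))-w\big)\tag{4.1}$$
is $C^1$-close to the identity. The map $G_p\circ g$ represents $\Xi(p)$, and its Beltrami coefficient is holomorphic in $p$.

Thus $E=F\circ\Xi$ is holomorphic on $\mathcal N$.

**Step 2: $E$ vanishes on the cusp.** Apply §3 at the double zero, with $\overline D\subset\operatorname{int}K$. Let $g_\sigma=z+O(1/z)$ solve the Beltrami equation on $\mathbb C$ with coefficient $\mu_\sigma$.

Extend $q_\sigma|_U$ to $\mathbb C$ by $P_{p(1)}dz^2$, and push it forward by $g_\sigma$. The result is entire, equals $(w^3+O(w))\,dw^2$ at infinity, and has a double zero at $s=g_\sigma(1)$. It is therefore $P_{p(s)}dw^2$. By uniqueness, $g_\sigma=f_{p(s)}$ off $K$, so $\Xi(p(s))=\Phi(\mu_\sigma)$.

The number $s$ is holomorphic in $\sigma$ and equals $1$ at $\sigma=0$. We check that it is not constant. Put
$$R_s=S_{p(s)}^2=\tfrac4{25}(w+2s)^3(w-3s)^2,$$
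and take $\pi=S_{p(1)}-S_{p(1)}(1)$. The functions $R_s\circ g_\sigma$ and $(S_{p(1)}(1)+\Psi_\sigma\circ\pi)^2$ are holomorphic on $D\subset X_\sigma$ and agree near $\partial D$. Evaluating them at $z=1$ gives $s^5R_1(1)=(S_{p(1)}(1)+\sigma)^2$.

Proposition 3.1 now gives
$$E(p(s))=0\quad\text{for $s$ near }1.\tag{4.2}$$

**Step 3: the transverse derivative.** Since $F$ is a retraction for $q_\sigma$, Lemma 2.2(1) applies at $X_\sigma$ with some real constant $\theta(\sigma)$. Choose $\nu_0$ compactly supported in $X\setminus\overline D$ with $\int\nu_0q=1$. Then
$$\theta(\sigma)=\partial_t|_{t=0}F(\Phi(\mu_\sigma+t\nu_0))$$
is holomorphic in $\sigma$. Being real, it is the constant $\theta$.

Use (4.1) with $g=g_\sigma$ and $p_0=p(s)$. In the chart $w=g_\sigma(z)$ of $X_\sigma$, the vector $\partial_b\Xi$ is represented by the compactly supported differential $\bar\partial(\chi v)$, where
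$$v=(\partial_bf_p)\circ g_\sigma^{-1}=-\partial_bS_p/S_p'.$$
The last equality follows by differentiating $S_p\circ f_p=S_{p(1)}$. At infinity,
$$S_p'=w^{3/2}\big(1+\tfrac a2w^{-2}+O(w^{-3})\big),\qquad \partial_bS_p=-w^{-1/2}\big(1-\tfrac a{10}w^{-2}+O(w^{-3})\big).$$
Hence $vP_p=w+\frac{2a}5w^{-1}+O(w^{-2})$. By Stokes' theorem,
$$\int\bar\partial(\chi v)\,P_p\,dA=\frac1{2i}\oint vP_p\,dw=\frac{2\pi a}5 .$$
Therefore
$$\partial_bE(p(s))=-\tfrac{6\pi}5\,\theta s^2\quad\text{for $s$ near }1.\tag{4.3}$$

**Step 4: the contradiction.** By analytic continuation along $[0,1]$, equations (4.2) and (4.3) hold near $s=0$. Write $E=\sum e_{jk}a^jb^k$ there.

On the cusp, $b$ is the only monomial of order $s^3$, and $ab$ is the only one of order $s^5$. So (4.2) forces $e_{01}=e_{11}=0$. Then $\partial_bE(p(s))=O(s^3)$, which contradicts (4.3) because $\theta\ne0$. ∎

## 5. Proofs of Theorems A and B

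Multiplying $q$ by a nonzero constant only rotates the parameter of its disc. By Lemma 2.1, it suffices to verify (a) and (b) for a multiple of $q$.

**Proof of Theorem B.** The substitution $z=c(w+2)/3$ sends $I$ to $[0,5c/3]\subset\Delta$. This gives (a).

For (b), put $\varphi_0=z(z-c)^2$. Near the unit circle define
$$v(z)=\overline{\int_{1/\bar z}^{z}\sqrt{\varphi_0}}\Big/\sqrt{\varphi_0(z)},$$
integrating along the radial segment. This does not depend on the branch of the root. It vanishes on the circle and satisfies $\bar\partial v=\mu_q$.

Let $\chi$ be a cutoff supported near the circle and equal to $1$ in a smaller neighbourhood of it. Then $\nu=\mu_q-\bar\partial(\chi v)$ has compact support in $\Delta$. By Stokes' theorem, $\bar\partial(\chi v)$ annihilates polynomials, which are dense in $Q(\Delta)$. ∎

**Proof of Theorem A.** In dimension at most $1$, $T(X)$ is a point or a disc. By [M, GM], we may assume $\dim Q(X)\ge4$. Choose four independent differentials, and a chart $z$ centred at a point where their Wronskian is nonzero.

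For $\varphi=\varphi(z)dz^2$, let $J_\varepsilon\varphi\in\mathbb C^4$ consist of the successive divided differences of $\varphi(z)$ at the nodes $\varepsilon,\varepsilon,-2\varepsilon,0$. As $\varepsilon\to0$, these tend to the first four Taylor coefficients. So the equation $J_\varepsilon\varphi=(0,0,0,1)$ has solutions of uniformly bounded norm. Let $q_\varepsilon\in Q(X)$ be a solution of least norm. It exists by Montel's theorem and Fatou's lemma.

The first variation of the norm shows that $\int\mu_{q_\varepsilon}\varphi=0$ on $\ker J_\varepsilon$. This functional is therefore a linear combination of the components of $J_\varepsilon$. By Cauchy's formula, each component is represented by a compactly supported Beltrami differential. This proves (b).

We have $q_\varepsilon=(z-\varepsilon)^2(z+2\varepsilon)k_\varepsilon(z)\,dz^2$, where $k_\varepsilon(0)=1$ and the $k_\varepsilon$ are uniformly bounded on a fixed disc. On $|w|\le5$, the holomorphic functions
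$$R^\varepsilon(w)=\Big(\int_{-2}^w(\xi-1)\sqrt{(\xi+2)k_\varepsilon(\varepsilon\xi)}\,d\xi\Big)^2$$
converge to $R=\frac4{25}(w+2)^3(w-3)^2$. Multiply them by constants tending to $1$ so that $R^\varepsilon(1)=R(1)$.

The critical points of $R^\varepsilon$ are $-2$, $1$, and a double zero near $3$. They have the same local degrees and critical values as those of $R$. Hence $R^\varepsilon=R\circ\phi_\varepsilon$ on $|w|\le4$, for conformal maps $\phi_\varepsilon\to\mathrm{id}$. Indeed, near a critical point one obtains $\phi_\varepsilon$ by subtracting the critical value and extracting roots, and elsewhere one uses a local inverse of $R$. These local solutions agree on overlaps because they are close to the identity.

In the coordinate $\phi_\varepsilon(z/\varepsilon)$, the differential $q_\varepsilon$ is a multiple of $(dR)^2/4R=(w-1)^2(w+2)\,dw^2$. This proves (a). ∎

## 6. Finite type: transverse Lyapunov exponents vanish

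One direction of Theorem C is Kra's theorem. For the other, suppose that $g\ge5$ and that some $q$ with an odd zero in $X$ has a retraction. Let $\mathcal Q$ be its stratum component, with punctures marked. Let $\mathcal R\subset\mathcal Q$ be the set of differentials with retractions. It is closed and $GL_2^+(\mathbb R)$-invariant.

From now on we fill in the punctures, and write $\Sigma$ for the set of punctures and zeros. A point $x$ has cone angle $m(x)\pi$, where $m=\operatorname{ord}q+2$. We call $x$ *even* or *odd* according to $m(x)$.

Let $(\widehat X,\omega)$ be the connected double cover on which $q=\omega^2$. Period coordinates take values in the anti-invariant cohomology $H^1_-(\widehat X,\widehat\Sigma;\mathbb C)$. Let $\mathrm{pr}$ be the projection to $H^1_-(\widehat X;\mathbb C)$. Its kernel is spanned by the rel deformations of the even points of $\Sigma$. We pass to finite covers of strata to remove orbifold points.

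We use the following results.

**(I)** A closed invariant set is a finite union of affine invariant submanifolds [EMM]. Each such $\mathcal M$ is locally defined by real linear equations in period coordinates. Its unit-area locus carries an ergodic $SL_2(\mathbb R)$-invariant probability measure of full support. The space $\mathrm{pr}(T\mathcal M)$ is symplectic [AEM].

**(II)** $\mathcal R$ is *cylinder-free*: shearing or stretching any single cylinder preserves it ([GM]; [AANZ, Corollary 2.4]).

**(III)** A proper cylinder-free affine invariant submanifold is a full locus of covers of a genus zero stratum ([AW], as stated in [AANZ, Theorem 2.5]).

**(IV)** $\mathcal R\ne\mathcal Q$. This follows from [AANZ, Theorem 1.3], which says that almost every differential in $\mathcal Q$ has no retraction, except possibly for five families of strata in genus $2$ and $3$.

Fix a maximal affine invariant submanifold $\mathcal M\subset\mathcal R$. Near almost every point of $\mathcal M$, the set $\mathcal R$ is a single linear sheet of $\mathcal M$. Hence $\mathcal M$ is cylinder-free, and Proposition 3.1 gives
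$$\ker\mathrm{pr}\subset T\mathcal M.\tag{6.1}$$
Let $W\subset H^1_-(\widehat X;\mathbb R)$ be the symplectic complement of $\mathrm{pr}(T\mathcal M)$. By (IV) and (6.1), $W\neq0$.

**Proposition 6.1.** *All Kontsevich–Zorich Lyapunov exponents on $W$ vanish.*

*Proof.* Let $\delta(q)$ be $1$ minus the Carathéodory length of the unit tangent vector $\mu_q$. By Montel's theorem, $\delta$ is lower semicontinuous. By Lemma 2.1, it vanishes exactly on $\mathcal R$. Write $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\phi$ be rotation by $\phi$.

*An upper bound.* Fix $q_0\in\mathcal M$ with retraction $F$, and put $q_\varepsilon=q_0+\varepsilon v$ in period coordinates. We claim that, for small real $\varepsilon$ and all $T>0$,
$$\int_0^{2\pi}\!\!\int_0^T\delta(g_tr_\phi q_\varepsilon)\,dt\,d\phi\le C\varepsilon^2e^{2T}.\tag{6.2}$$

Restrict $F$ to the disc of $q_\varepsilon$, and compose with an automorphism of $\Delta$ so that the result has the form $z\,k_\varepsilon(z)$. The number $|k_\varepsilon(0)|\le1$ is smooth in $\varepsilon$ and equals $1$ at $\varepsilon=0$. Hence $1-|k_\varepsilon(0)|^2=O(\varepsilon^2)$. By Parseval's identity, the same bound holds for the mean of $1-|k_\varepsilon|^2$ on every circle centred at $0$.

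The surface $g_Tr_\phi q_\varepsilon$ corresponds to $z=e^{-2i\phi}\tanh T$. Along the radius to $z$, the hyperbolic speed of $F$ is at most $1-\delta$. Thus
$$\int_0^T\delta\,dt\le\operatorname{artanh}|z|-\operatorname{artanh}|zk_\varepsilon(z)|\le e^{2T}(1-|k_\varepsilon(z)|^2).$$
Integrating in $\phi$ gives (6.2).

*A positive exponent violates this bound.* Suppose the top exponent $\lambda$ of $W$ is positive. It is also the top exponent of the real flat bundle $\mathcal E=\mathrm{pr}^{-1}(W)$, because $\ker\mathrm{pr}$ has zero exponents. Since $\mathcal E\cap T\mathcal M\subset\ker\mathrm{pr}$, the top Oseledets space $\mathcal E^+$ meets $T\mathcal M$ trivially.

Measure vectors by the continuous norm $\|u\|=\sup|u(\gamma)|/|\omega(\gamma)|$, where $\gamma$ ranges over saddle connections. Choose $\alpha>0$ and a compact set $K$ of positive measure with two properties. Near each point of $K$, the set $\mathcal R$ is a single linear sheet of $\mathcal M$. Over $K$, every $u\in\mathcal E^+$ satisfies $\operatorname{dist}(u,T\mathcal M)\ge2\alpha\|u\|$.

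By compactness and semicontinuity, there are $\rho,c>0$ such that
$$\delta(x+u)\ge c\quad\text{if }x\in K,\ \ \rho/e\le\|u\|\le\rho,\ \ \operatorname{dist}(u,T_x\mathcal M)\ge\alpha\|u\|.\tag{6.3}$$

By the theorems of Birkhoff, Oseledets and Fubini, we can choose $q_0$ and $v\in\mathcal E_{q_0}$ so that the following hold for almost every $\phi$:

- the orbit $x_t=g_tr_\phi q_0$ visits $K$ with a positive limiting frequency;
- the parallel transport $v_t$ of $v$ has exponent $\lambda$, and its direction approaches $\mathcal E^+$.

The action is linear in periods. So $g_tr_\phi q_\varepsilon$ is the endpoint of the segment from $x_t$ with vector $\varepsilon u_t$, where
$$u_t=(e^t\cos\phi+ie^{-t}\sin\phi)v_t,\qquad t^{-1}\log\|u_t\|\to1+\lambda.$$

Put $\varepsilon=e^{-\ell}$ and integrate (6.2) over $\ell\ge(1+\lambda/2)T$. The right side becomes $O(e^{-\lambda T})$.

To estimate the left side, choose $\beta<1$ with $\beta(1+\lambda)>1+\lambda/2$. Fix a typical $\phi$ and a large $T$. For each $t\in[\beta T,T]$ with $x_t\in K$, estimate (6.3) applies on an $\ell$-interval of length $1$ inside the range of integration. Hence the integral over $(t,\ell)$ tends to infinity for almost every $\phi$. By Fatou's lemma the left side tends to infinity, a contradiction.

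So $W$ has no positive exponent. Since $W$ is symplectic, all its exponents vanish. ∎

## 7. Proof of Theorem C

By (III), the surfaces in $\mathcal M$ are pullbacks under maps $f\colon X\to Y$ of degree $N\ge2$, where $Y$ is a flat sphere. The set $\Sigma'$ of singular and marked points of $Y$ contains $f(\Sigma)$ and all branch values. Every deformation of $(Y,\Sigma')$ in its stratum lifts to $\mathcal M$, and $T\mathcal M$ is the pullback of the tangent space of that stratum.

Call $y\in\Sigma'$ a *pole* if $m(y)=1$ and a *zero* if $m(y)\ge3$. We have $\sum_y(m(y)-2)=-4$. Call a pole *flat* if all local degrees above it equal $2$.

### Three constraints

**Ramification.** By (6.1), the rel vector of each even $x\in\Sigma$ is a pullback. Pullback is injective on absolute cohomology, so it is the pullback of a rel vector. Therefore $f(x)$ is even, and $x$ is the only point of $\Sigma$ above it. This gives:

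**(R)** *Above a pole, each local degree is $2$ or odd. Above an odd zero, each local degree is odd. Above an even zero there is just one point.*

**Exponents.** Put $w(m)=m-4/m$ for even $m$, and $w(m)=m+2/m$ for odd $m$. Let $\Lambda^\pm$ be the sums of the nonnegative exponents on $H^1_\pm(\widehat X)$, and let $c_{\rm area}$ be the area Siegel–Veech constant. The formulas of [EKZ, Theorem 2], whose regularity hypothesis holds by [AMY], read
$$24\Lambda^+=\sum_x\Big(m-\frac4m\Big)+8\pi^2c_{\rm area},\qquad 24\Lambda^-=\sum_xw(m)+8\pi^2c_{\rm area}.$$

For the stratum of $Y$ we have $\Lambda^+=0$. By Proposition 6.1, $\Lambda^-$ is the same upstairs and downstairs. After normalizing areas, a cylinder of circumference $l$ lifts to cylinders of the same total area and of circumference at most $\sqrt N\,l$. So $c_{\rm area}(\mathcal M)\ge c_{\rm area}(Y)/N$. Together these give
$$\sum_{x\in X}w(m(x))+\frac1N\Big(12+\sum_{y\in\Sigma'}\frac{2(m-1)(m-2)}m\Big)\le\sum_{y\text{ odd}}\frac6{m(y)}.\tag{7.1}$$
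The bracket equals $\sum_y(4/m-m)$, rewritten using $\sum_y(m-2)=-4$.

**Cylinders.** Take a simple arc joining two poles and otherwise avoiding $\Sigma'$. Let $\gamma$ bound a thin neighbourhood of it. Let $\gamma_i$ be the components of $f^{-1}(\gamma)$, of degrees $N_i$. They cut $X$ into *inner* pieces, lying over the neighbourhood, and *outer* pieces. By (R) and the Riemann–Hurwitz formula, an inner piece without odd points is an annulus.

Move the two poles close together along the arc. The arc becomes a saddle connection, and $\gamma$ becomes the core of a cylinder. Let $\widehat\gamma$ and $\widehat\gamma_i$ be the anti-invariant homology classes of the lifts to the double covers, oriented by $\omega$.

Shearing the cylinder containing $\gamma_i$ is tangent to $\mathcal M$. Hence the Poincaré dual of $\widehat\gamma_i$ is a pullback from $\widehat Y$. Pushing forward identifies it:
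$$\widehat\gamma_i=(N_i/N)\,\widehat f^{\,!}\widehat\gamma,\tag{7.2}$$
where $\widehat f^{\,!}$ denotes full preimage. We deduce:

**(S)** *If $i\ne j$, then $q$ is the square of a $1$-form on some component of $X\setminus(\gamma_i\cup\gamma_j)$.*

Indeed, $N_j\widehat\gamma_i-N_i\widehat\gamma_j$ bounds a nonzero anti-invariant combination of complementary regions in $\widehat X$. A region with nonzero coefficient is not preserved by the covering involution, so the double cover is trivial over its image.

We describe $f$ by its monodromy along a *geometric system* of loops: simple loops around the points of $\Sigma'$, meeting only at the base point.

**Lemma 7.1.** *Suppose $N>2$, and every arc joining two flat poles has a single inner piece. Let $a,b,c$ be the monodromies of three flat poles in a geometric system. Then $ab$ has two cycles $O,O'$, which $a$ and $b$ exchange and $c$ preserves.*

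*Proof.* The fixed-point-free involutions $a,b$ generate a transitive group. It is therefore dihedral and acts simply transitively. Its reflections exchange the two cycles of $ab$, and each reflection is a conjugate of $a$ or $b$ by a power of $ab$.

If $c$ moved a sheet $i$ to the other cycle, then $c(i)=\varrho(i)$ for some reflection $\varrho$. The group $\langle\varrho,c\rangle$ would preserve $\{i,c(i)\}$. But Dehn twisting around the first two poles produces an arc with monodromy pair $(\varrho,c)$, so this group is transitive. That forces $N=2$. ∎

We now rule out every case.

### Case 1: $N=2$

The cover $\widehat X\to Y$ has group $(\mathbb Z/2)^2$. Its intermediate double covers are $X$, $\widehat Y$ and a third curve $Z$, and $W=H^1(Z;\mathbb R)$.

By the Kontsevich–Forni formula [FMZ], the sum of the nonnegative exponents on $W$ is the mean squared norm of the derivative of the period matrix of $Z$ along Teichmüller discs. By Proposition 6.1, this derivative vanishes. Since $\mathcal M$ has a dense orbit, the Jacobian of $Z$ is constant.

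The branch points of $Z\to Y$ move freely, so Torelli's theorem forces $Z$ to have genus zero. This contradicts $W\ne0$.

### Case 2: $Y$ has a zero and $N$ is odd

For $y\in\Sigma'$ with $m=m(y)$, define
$$\kappa(y)=\sum_{f(x)=y}w(m(x))-\frac{6}{m}\mathbf 1_{m\text{ odd}}-3(m-2)+\frac{2(m-1)(m-2)}{Nm}.$$
Then (7.1) says $\sum_y\kappa(y)\le12-12/N$.

Every pole has an odd preimage, where $w\ge3$. So $\kappa\ge0$ at poles, and clearly also when $m=2$. At a zero, (R) shows that the first sum is at least $Nm+2/(Nm)$ for odd $m$, and equals $Nm-4/(Nm)$ for even $m$. Thus $\kappa\ge(N-3)m+4\ge3N-5$ at a zero. The inequality $3N-5\le12-12/N$ forces $N=3$.

Now $\sum\kappa\le8$, and at a zero the same estimates give $\kappa\ge4+2m/3-4/m$. Put $D(y)=\sum_{f(x)=y}(m(x)-2)$. We claim that
$$D(y)\le3\kappa(y)+(m-2)-8\cdot\mathbf 1_{m\ge3}.$$

- At a pole, the ramification types $(2,1)$, $(3)$ and $(1,1,1)$ give $(D,\kappa)=(-1,0)$, $(1,\frac23)$ and $(-3,6)$.
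- For $m=2$, we have $0\le D\le\kappa$.
- At a zero, use $D\le3m-2$ and the lower bound for $\kappa$.

Summing gives $4g-4\le24-4-8=12$, contrary to $g\ge5$.

### Case 3: $Y$ has a zero and $N\ge4$ is even

Call an arc between poles *good* if every outer piece contains an odd point. By (R), all arcs are good if $Y$ has an odd zero. Otherwise $Y$ has an even zero and at least six poles. The outer piece is then unique, and an arc is good whenever some third pole is not flat.

Suppose a good arc has more than one curve $\gamma_i$. For any $i\ne j$, the component in (S) contains no outer piece. It is therefore an inner annulus bounded by $\gamma_i$ and $\gamma_j$. Each curve bounds only one inner piece, so there are exactly two curves and one inner piece. Hence, for a good arc with monodromies $a,b$, one of the following holds:

- $ab$ is an $N$-cycle;
- both poles are flat and $\langle a,b\rangle$ is transitive.

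Since $X$ has an odd point, all arcs between flat poles are good. So Lemma 7.1 applies. If there were four flat poles, with monodromies $a,b,c,d$, then $c$ and $d$ would both preserve $O$. This contradicts the transitivity of $\langle c,d\rangle$.

So at most three poles are flat. If $Y$ has an odd zero, choose three poles of which at least two are not flat. Otherwise choose three non-flat poles. In both cases, all three pairwise products of their monodromies are $N$-cycles, hence odd permutations. This is impossible, because two of the three monodromies have the same sign.

### Case 4: $Y$ has no zero

Now $Y$ is a pillowcase with four poles. Replace it by $(\mathbb C/\Lambda)/\pm1$, where $\Lambda$ is the lattice of absolute periods of $\omega$ and the origin is the image of an odd point. Mark the four poles and the images of the even points of $\Sigma$. By (6.1), $\mathcal M$ is still a full locus of covers, and now $\widehat f_*$ is surjective on integral homology. By Case 1, $N>2$.

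We have $w(m)\ge m-2$ always, and $w(m)>m$ for odd $m$. If $X$ has $k$ odd points, (7.1) therefore gives $4g-4+2k<24$. Since $k$ is even and positive and $g\ge5$, we get $k=2$. Hence $N$ is even, both odd points lie over the same pole, and the other three poles are flat.

In (7.2), $\widehat\gamma$ is twice a primitive class of the torus $\widehat Y$. Since $\widehat f_*$ is surjective, $\widehat f^{\,!}$ preserves primitivity. So each $2N_i/N$ is an integer, and there are at most two curves $\gamma_i$. For an arc between flat poles every inner piece is an annulus, so there is just one. Thus Lemma 7.1 applies.

Take a geometric system with monodromies $a,b,z_1,\dots,z_l,c,d$, in this order. Here $a,b,c$ belong to the flat poles and $d$ to the remaining pole. Let $O,O'$ be the cycles of $ab$. The permutation $cd$ has one or two cycles.

*Suppose $cd$ has one cycle.* Label the sheets by $\mathbb Z/N$ so that $cd$ is translation by $1$. Dehn twists around the last two poles replace $c$ by $(cd)^jc(cd)^{-j}$ and fix $a$ and $b$. By Lemma 7.1, $c$ preserves every translate of $O$. So each $c(i)-i$ lies in the translation stabilizer of $O$. That subgroup has even index, because $|O|=N/2$.

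Thus $c$ preserves the parity of sheets and $d$ reverses it. All cycles of $d$ then have even length, contradicting the existence of odd points.

*Suppose $cd$ has two cycles.* Consider the arc joining the last two poles. An inner piece without odd points would be bounded by both curves, leaving no inner piece to contain the odd points. So every inner piece contains an odd point. The outer piece is unique, since $\langle a,b\rangle$ is transitive. By (S), $q$ is a square on it.

This gives a two-colouring of the sheets that $a$ and $b$ reverse and every $z_i$ preserves. The colour classes must be $O$ and $O'$. They are preserved by $c$, and hence by $d$, since the product of all the monodromies is trivial. So $f$ factors through the double cover of $Y$ branched at the first two poles. Then $\widehat f$ factors through an isogeny of degree two, contradicting the surjectivity of $\widehat f_*$.

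All cases are impossible, and Theorem C follows. ∎
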